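\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\Bit}{\{0,1\}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\MCSP}{\mathrm{MCSP}}
\newcommand{\MKTP}{\mathrm{MKTP}}
\newcommand{\NAND}{\mathrm{NAND}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\SZK}{\mathsf{SZK}}

\title{Minimum Circuit Size for NAND Circuits Is NP-Hard\\
under Randomized Quasi-Polynomial Reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Minimum Circuit Size Problem ($\MCSP$) for circuits of
fan-in-two NAND gates is $\NP$-hard under randomized quasi-polynomial-time
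mapping reductions without false negatives. The result is unconditional. It
concerns total, single-output functions given by their truth-tables, and
circuits of unrestricted depth and fan-out. Earlier $\NP$-hardness results for
fan-in-two circuits needed partial functions, many outputs, oracle gates, or
unproven assumptions. The proof rests on a property of circuits that come close
to Shannon's counting bound: they contain many wires that matter only on rare
inputs, and the first few gates of the circuit already confine those inputs. We
build a function that a circuit of this kind can compute only if a given formula
is satisfiable.
\end{abstract}

\section{Introduction}\label{sec:intro}

The Minimum Circuit Size Problem ($\MCSP$) asks whether a Boolean function,
presented as a truth-table, has a circuit with at most a given number of gates.
The problem lies in $\NP$ and is older than the theory of $\NP$-completeness
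\cite{Tra}, yet it has resisted classification by that theory. Whether it is
$\NP$-hard has been the central question about it since the work of Kabanets and
Cai \cite{KC}.

Factoring and all of Statistical Zero Knowledge ($\SZK$) reduce to $\MCSP$ under
randomized reductions \cite{ABK,AD}. Allender, Grochow, van Melkebeek, Moore, and
Morgan \cite{AGM} used a compression oracle to measure entropy. They obtained
zero-error reductions from Graph Isomorphism and related problems to $\MKTP$, the
analogue of $\MCSP$ for a time-bounded Kolmogorov measure. They asked whether such
reductions exist to $\MCSP$, whether they exist from all of $\SZK$, and how
$\MKTP$ and the various versions of $\MCSP$ relate to one another. They also
pointed out that, by a theorem of Hirahara and Watanabe \cite{HW}, their method
needs substantial change to get past $\mathsf{AM}\cap\mathsf{coAM}$.

Later work proved $\NP$-hardness after modifying the problem. This was done for
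circuits with access to a given oracle \cite{Ila20a}, for functions with many
outputs \cite{ILO}, for partial functions \cite{Hir}, for circuits with
random-oracle gates \cite{Ila23}, and, under randomized quasi-polynomial
reductions, for constant-depth formulas \cite{Ila20b}. Hirahara and Ilango
\cite{HI} proved that $\MCSP$ itself is $\NP$-hard under quasi-polynomial
reductions, given one cryptographic assumption and two circuit lower bound
assumptions. See \cite{Gaj,HV} for recent accounts of the question.

\paragraph{Contributions.}
We give an unconditional reduction. In the rest of the paper, circuits consist
of NAND gates of fan-in two, with no bound on depth or fan-out. We write $\CC(f)$
for the least number of gates that computes $f$, and $\MCSP$ refers to this
measure.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a sufficiently long 3-CNF formula
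$\varphi$, runs in time $2^{\polylog|\varphi|}$ and outputs the truth-table of a
function $f:\Bit^n\to\Bit$ and an integer $s$ such that the following hold.
\begin{enumerate}
\item[(a)] If $\varphi$ is satisfiable, then always
$\CC(f)\le s+s/\log^{196}s$.
\item[(b)] If $\varphi$ is unsatisfiable, then $\CC(f)>s+s/\log^{170}s$ with
probability $1-o(1)$.
\end{enumerate}
\end{theorem}

The same holds for NOR gates, by duality. We have not tried to optimize the
exponents.

\begin{corollary}\label{cor:main}
$\MCSP$ has a bounded-error quasi-polynomial-time algorithm if and only if all of
$\NP$ does. Every problem in $\NP$ or in $\SZK$ reduces to $\MCSP$ with zero-sided
error in quasi-polynomial time.
\end{corollary}

\begin{proof}
The first statement is immediate. For the second, a negative answer of the
oracle proves that $\varphi$ is unsatisfiable. If $\varphi$ is satisfiable, then
amplification and self-reducibility produce a satisfying assignment, which we can
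check. This handles $\NP$. Finally,
$\SZK\subseteq\mathsf{AM}\cap\mathsf{coAM}\subseteq\mathsf{ZPP}^{\NP}$
\cite{For,AH}.
\end{proof}

In particular, Graph Isomorphism, $\MKTP$, and circuit minimization over every
other finite basis reduce to $\MCSP$ in this sense. This answers the questions of
\cite{AGM} about reductions to $\MCSP$, for the NAND basis and with
quasi-polynomial in place of polynomial time.

\paragraph{Main Idea.}
As in \cite{AGM}, we compare description size with entropy. We draw a circuit $C$
with about $s$ gates from a distribution whose entropy nearly exhausts Shannon's
count of such circuits, and we arrange that $f$ essentially determines $C$. A
circuit for $f$ with little more than $s$ gates is then nearly incompressible.
This is so whether or not $\varphi$ is satisfiable. What separates the two cases
is the \emph{order} in which the circuit has to do its work.

Fix a few assignments to the inputs of $C$, called rows, and cut the table of
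outputs of $C$ on those rows into short keys. An input to $f$ names a row and
contains several encryptions of an \emph{address}, which is a short list of
positions in the row. Each encryption uses its own set of keys. If the
encryptions are consistent, $f$ reports an output of $C$ on the row with the
addressed positions flipped. A small circuit has room for only one copy of $C$,
so it must decrypt the address before it evaluates $C$. But the keys are outputs
of $C$.

We choose the sets of keys by means of the PCP theorem. If $\varphi$ is
satisfiable, a tiny fraction of the keys suffices to decrypt every address, and
we hard-wire those. Flipping a few positions rarely changes a key. Hence the one
evaluation of $C$ also supplies the remaining keys, and consistency can be checked
afterwards. This late check is what allows $f$ to be total.

If $\varphi$ is unsatisfiable, we rule out a small circuit $D$ in three steps.
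\begin{enumerate}
\item Since $D$ is nearly incompressible, it contains $s/\polylog(s)$ long paths
of fan-out one, with many side inputs that come from a short initial segment of
$D$. On a random input, all these paths are blocked by a side input of value 0.
\item The initial segment is too small to hold the keys needed for decryption.
To the side inputs, some encryptions of an arbitrary address therefore look like
random inputs.
\item We can thus erase the wire at the far end of each path and still recover
$C$ by majority votes. This compresses $D$, a contradiction.
\end{enumerate}
The first step has no counterpart for oracle gates, which is how the argument
avoids the barrier of \cite{HW}.

Hiding a secret behind sets of keys, so that a small program that recovers it
must know a solution to a covering problem, is the idea of Hirahara's reduction
for partial functions \cite{Hir}; see also \cite{Ila20a}. Erasing memory cells
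and recovering the data from the surviving queries is a technique from succinct
data structures \cite{Gol}. The late check, and the use of the counting bound to
find erasable wires in an unrestricted circuit, appear to be new.

\paragraph{Open Problems.}
Our reduction does not run in polynomial time, and we do not prove
Theorem~\ref{thm:main} for the De Morgan basis or the full binary basis.
Section~\ref{sec:future} explains the obstacles.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary unless written $\ln$. Distance between distributions means
total variation distance. We use the inequalities of Chernoff--Hoeffding, Azuma,
and McDiarmid in their standard forms.

\subsection{Circuits and Their Codes}\label{sec:codes}

A \emph{reduced} circuit has $n+1$ input nodes, namely the variables and the
constant 1. Each of its gates has two distinct inputs and a path to the output,
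and no two gates have the same pair of inputs. Every circuit can be reduced
without adding gates: replace $\NAND(v,v)$ by $\NAND(v,1)$ and merge duplicates,
in topological order, and then delete unused gates.

Number the input nodes $1,\dots,n+1$. Choose an order on the two inputs of each
gate, and traverse the circuit depth-first from the output. At an input node or an
already completed gate $v$, write the token ``push $v$''. At any other gate,
traverse both inputs, write the token ``NAND'', and give the gate the next free
number. The resulting stack program is a \emph{code} of the circuit. If the
circuit has $t$ gates, the code has $t$ NANDs and $t+1$ pushes. A gate is
determined by its pair of inputs, so different orders give different codes. Thus
a reduced circuit with $t$ gates has exactly $2^t$ codes.

The \emph{reference distribution} on strings of $2t+1$ tokens has independent
tokens. Token $i$ is NAND with probability $1/2$, and otherwise pushes a uniform
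element of $[n+1+\lfloor i/2\rfloor]$, which we call its \emph{range}. In a code,
fewer than half of the tokens up to any point are NANDs, and the $j$-th push
occurs at a position at most $2j-1$. Hence every code with $t$ gates has reference
probability at least $1/Z_t$, where
\begin{equation}\label{eq:Z}
Z_t = 2^{2t+1}\,(n+t+1)!.
\end{equation}

\subsection{A Covering Problem}

We use the PCP theorem with parallel repetition in the following form
\cite{ALMSS,Raz}. Given $\varphi$ and $\delta\in(0,1/2)$, one can construct in
time $|\varphi|^{O(\log(1/\delta))}$ a left-regular bipartite multigraph
$(U,V,E)$, an alphabet $\Sigma$ of size $\poly(1/\delta)$, and maps
$\pi_e:\Sigma\to\Sigma$ for $e\in E$. A labeling of the vertices satisfies
$e=(u,v)$ if $\pi_e$ maps the label of $u$ to that of $v$. If $\varphi$ is
satisfiable, some labeling satisfies all edges. Otherwise none satisfies more than
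a fraction $\delta$.

A \emph{constraint} on $[m]$ is a list of subsets of $[m]$, called its
\emph{branches}. A set $S\subseteq[m]$ is a \emph{cover} for a collection of
constraints if it contains some branch of each. The next lemma is a variant of
the hardness of minimum monotone satisfying assignment \cite{DS}.

\begin{lemma}\label{lem:cover}
Given $\varphi$ and a power of two $B\ge2$, one can construct in time
$|\varphi|^{O(\log B)}$ a collection of constraints on a set $[m]$, each with
$r=\poly(B)$ branches of size at most $r$, such that the following holds. If
$\varphi$ is satisfiable, there is a cover of size $m/B$. Otherwise every cover
has size greater than $(1-1/B)m$.
\end{lemma}

\begin{proof}
Take $\delta=1/(16B^5)$. Let $H$ be a pairwise independent family of $\poly(B)$
maps from $\Sigma$ to $[B]$. The ground set is $U\times H$. Put
$S_{u,\alpha}=\{(u,h):h(\alpha)=1\}$. There is one constraint for every two edges
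$e=(u,v)$ and $e'=(u',v)$, possibly equal. Its branches are the sets
$S_{u,\alpha}\cup S_{u',\alpha'}$ with $\pi_e(\alpha)=\pi_{e'}(\alpha')$, and
enough copies of $\{u,u'\}\times H$ to make $r=|\Sigma|^2+2|H|$ branches. A
labeling $\alpha$ that satisfies all edges gives the cover
$\bigcup_u S_{u,\alpha(u)}$, of size $m/B$.

Conversely, let $S$ be a cover of size at most $(1-1/B)m$. Call $u$ light if $S$
misses at least a fraction $1/(2B)$ of $\{u\}\times H$. At least a fraction
$1/(2B)$ of $U$ is light. Let $\Sigma_u=\{\alpha:S_{u,\alpha}\subseteq S\}$. For
light $u$, the constraints with $e=e'$ show that $\Sigma_u\neq\emptyset$. By
Chebyshev's inequality, $S$ misses at most a fraction $B/|\Sigma_u|$ of
$\{u\}\times H$, so $|\Sigma_u|\le2B^2$.

Label each light $u$ by a random element of $\Sigma_u$. For each $v$ with a light
neighbor, fix an edge $e'=(u',v)$ with $u'$ light, and label $v$ by
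$\pi_{e'}(\alpha')$ for an independent random $\alpha'\in\Sigma_{u'}$. As $S$ is a
cover, every edge at a light vertex is satisfied with probability at least
$1/(4B^4)$. So some labeling satisfies a fraction at least $1/(8B^5)>\delta$ of
the edges, and $\varphi$ is satisfiable.
\end{proof}

\section{The Reduction}\label{sec:reduction}

In this section we prove Theorem~\ref{thm:main}, apart from four lemmas whose
proofs follow in later sections. Let $\lambda$ be the least power of two with
$\lambda\ge\log^2|\varphi|$, and set
\[
s=2^\lambda,\qquad k=\lambda^{200},\qquad R=s/k,\qquad J=s/\lambda^{161}.
\]
Let $B$ be $\lambda$ raised to a sufficiently large integer constant; the
requirements appear in Section~\ref{sec:random}. Apply Lemma~\ref{lem:cover} with
this $B$. The resulting instance has size $s^{o(1)}$, and $r=\poly(\lambda)$. All
estimates are for sufficiently large $\lambda$.

\subsection{The Random Circuit}\label{sec:C}

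The circuit $C$ has $R$ inputs, which we call \emph{sources}. It is built from
$R$ \emph{pieces}, one after the other. A piece is a formula with $k$ leaves and
$k-1$ NAND gates, numbered in postorder. Sources and gates are the \emph{nodes} of
$C$. There are $s$ nodes in all, and $N_i=R+(i-1)(k-1)$ of them precede piece $i$.
The \emph{shape} of piece $i$ is a uniformly random ordered binary tree with $k$
leaves. Each leaf is wired to a \emph{target}, chosen uniformly among the $N_i$
preceding nodes. All choices are independent. The outputs of $C$ are the
\emph{roots} $\rho_1,\dots,\rho_R$ of the pieces.

There are at least $4^k/(8k^2)$ shapes. Since $N_i>(i-1)k$, we have
$\prod_i N_i^k\ge(s-k)!\ge s!/s^k$. So every outcome $C_0$ satisfies
\begin{equation}\label{eq:atom}
\Pr[C=C_0]\le 2^{-2s+R\lambda}/s!.
\end{equation}

Let $p=(\sqrt5-1)/2$, so that $1-p^2=p$. If two independent bits are each 1 with
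probability $p$, then so is their NAND; this is the fixed point used by Valiant
\cite{Val}. Let $\mu$ be the distribution of two independent such bits.

We choose $B$ assignments $a_1,\dots,a_B$ to the sources, called \emph{rows}.
Split the sources into $\sqrt s$ equal classes. In each row, give all sources of a
class the same independent random bit, equal to 1 with probability within $1/s$ of
$p$. With probability $1-o(1)$, for all $y\ne y'$, the values of a uniformly
random source in $a_y$ and $a_{y'}$ are distributed within distance $s^{-1/5}$ of
$\mu$. In the analysis of the unsatisfiable case we fix rows with this property.

Let $\sigma_y(v)$ be the value of node $v$ on $a_y$, and let
$\sigma(v)=(\sigma_y(v))_{y\in[B]}$. The \emph{table} of $C$ is the $B\times R$
matrix $T=(\sigma_y(\rho_j))$.

Let $\Gamma_y(v)$ be the set of sources that have a directed path to $v$ along
which $\sigma_y$ alternates between 0 and 1. For a source $v$ this is $\{v\}$. A
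gate of value 0 has two inputs of value 1, and a gate of value 1 has an input of
value 0. By induction,
\begin{equation}\label{eq:force}
\text{every assignment that agrees with $a_y$ on $\Gamma_y(v)$ gives $v$ the value
$\sigma_y(v)$.}
\end{equation}
Put $\Gamma(v)=\bigcup_y\Gamma_y(v)$.

\subsection{The Function}\label{sec:f}

Let $g=\poly(\lambda)$ be the integer from Lemma~\ref{lem:rec} below, and set
$z=2kg\lambda$ and $w=3rzB$. An \emph{address} is a vector $\zeta\in\FF_2^z$, read
as a list of $2kg$ numbers of $\lambda$ bits. It names the sources whose numbers
occur in the list. We write $a_y^\zeta$ for $a_y$ with those sources flipped.

Split the roots into \emph{blocks} of $mw$ roots, leaving fewer than $mw$ over.
Split each block into $m$ groups of $w$ roots. For $i\in[m]$, the \emph{key}
$(\iota,y,i)$ is the string of values of the $i$-th group of block $\iota$ on row
$a_y$. An input to $f$ consists of
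\begin{itemize}
\item a \emph{header} $(\iota,e,y,j)$ of $4\lambda$ bits, naming a block, a
constraint, a row, and a root, and
\item matrices $A_1,\dots,A_r\in\FF_2^{z\times rw}$ and vectors
$c_1,\dots,c_r\in\FF_2^z$.
\end{itemize}
Let $\omega_b\in\FF_2^{rw}$ be the concatenation of the keys $(\iota,y,i)$ for $i$
in the $b$-th branch of $e$, padded with zeros. The input is \emph{valid with
address $\zeta$} if its header is in range and
\begin{equation}\label{eq:valid}
c_b=\zeta+A_b\,\omega_b\qquad\text{for all } b\in[r].
\end{equation}
We let $f$ equal 1 if and only if the input is valid with some address $\zeta$,
every root in block $\iota$ has the same value on $a_y^\zeta$ as on $a_y$, and
$\rho_j$ has value 1 on $a_y^\zeta$.

The input length is $n=\poly(\lambda)$. Given $C$ and the rows, each value of $f$
can be computed in time $\poly(s)$. So the reduction can write down the
truth-table in time $2^{\poly(\lambda)}=2^{\polylog|\varphi|}$. Sampling $C$ from
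fair coins adds an error of $o(1)$ in part (b) and none in part (a).

\subsection{Satisfiable Formulas}

Let $S$ be a cover of size $m/B$. Consider the differences between the values of
a block on $a_y^\zeta$ and on $a_y$, over all blocks, rows, and addresses. There
are fewer than $2^{z+2\lambda}$ of them. Hence some linear map
$G:\FF_2^{mw}\to\FF_2^{z+2\lambda}$ is nonzero on every nonzero difference. The
following circuit computes $f$. It rejects headers that are out of range.

\begin{enumerate}
\item Look up the keys $(\iota,y,i)$, $i\in S$, in a hard-wired table. Take a
branch $b$ of $e$ that lies in $S$, and compute $\zeta=c_b+A_b\omega_b$.
\item Compute $a_y^\zeta$.
\item Evaluate $C$ on $a_y^\zeta$.
\item Apply $G$ to the resulting values of block $\iota$. Reject unless the
outcome equals the hard-wired image under $G$ of the values of that block on
$a_y$.
\item All keys $(\iota,y,i)$ are now available. Reject unless \eqref{eq:valid}
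holds, and otherwise output the value of $\rho_j$.
\end{enumerate}
If the input is valid, step 1 finds its address. If the circuit accepts, the
input is valid with address $\zeta$ and the block is unchanged. So the circuit is
correct.

Step 3 uses fewer than $s$ gates. The keys in step 1 amount to at most
$B\cdot R/B=R$ bits. The $B\sqrt s$ bits that describe the rows, and the images in
step 4, also amount to at most $R$ bits. So all lookups, and the selection of
block $\iota$ and root $j$, cost $O(R\lambda)$ gates. In step 2 we mark the
sources named by $\zeta$ as follows. Sort the $R$ source numbers together with the
entries of $\zeta$, compare neighbors, and sort back. With Batcher's network
\cite{Bat} this costs $O(R\lambda^3)$ gates. Everything else involves a single
block and costs $s^{o(1)}$ gates. The total is at most
$s+R\lambda^4=s+s/\lambda^{196}$, which proves part (a).

\subsection{Unsatisfiable Formulas}

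The following notions describe the inputs on which a long path can be unblocked.

\begin{definition}[prefix and test]
A \emph{prefix} is a circuit $\Pi$ with $s/\lambda^3$ numbered gates on the $n+1$
input nodes, with no designated output. A \emph{probe} is a gate of $\Pi$ or the
NAND of two gates of $\Pi$. A \emph{test} of $\Pi$ is the set of all $x\in\Bit^n$
on which at most $\lambda^8$ given probes all have value 1. A test is
\emph{sparse} if its density is at most $s^{-8}$.
\end{definition}

The prefix of a code consists of its first $s/\lambda^3$ gates. Our first lemma
holds for all circuits and does not refer to $f$. It says that about $J$ bits of a
code can be saved at the price of errors inside a few sparse tests.

\begin{lemma}[Erasure Lemma]\label{lem:erase}
Let $s/2\le t\le2s$. There is a map $\kappa\mapsto\kappa^*$ on the codes of
reduced circuits with $t$ gates that takes at most $2^{1-J}Z_t$ values and has the
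following properties. If $\kappa$ is a code of $D$ with prefix $\Pi$, then
\begin{enumerate}
\item[(i)] $\kappa^*$ determines a function that agrees with $D$ outside a union
of at most $J$ sparse tests of $\Pi$, and
\item[(ii)] $\kappa^*$ and $D$ together determine $\kappa$.
\end{enumerate}
\end{lemma}

Call a triple $(\iota,e,y)$ \emph{safe} for $\Pi$ if, for every sparse test $U$ of
$\Pi$, every $j$, and every $\zeta$, at most a fraction $s^{-2}$ of the valid
inputs with header $(\iota,e,y,j)$ and address $\zeta$ lie in $U$. This notion
depends on $C$ only through its table. The next lemma is the only place where
unsatisfiability is used.

\begin{lemma}[Hiding Lemma]\label{lem:hide}
Suppose $\varphi$ is unsatisfiable. All but at most $2^{s/(32\lambda)}$ matrices
$T\in\Bit^{B\times R}$ have the following property. For every prefix $\Pi$ and
every set of at most $s^{0.6}$ blocks, there is a triple that is safe for $\Pi$
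and whose block lies outside the set.
\end{lemma}

The last two lemmas concern the random circuit $C$.

\begin{lemma}[Reconstruction Lemma]\label{lem:rec}
There are an integer $g=\poly(\lambda)$ and a procedure, which may depend on the
rows, such that the following hold with probability $1-o(1)$.
\begin{enumerate}
\item[(i)] $\sum_v|\Gamma(v)|\le gs$.
\item[(ii)] For every $y$ and every set $X$ of at most $\sqrt s$ sources, the
procedure recovers $C$ from $y$, $X$, $s$ bits of advice, and the values of all
roots on all $a_y^\zeta$ such that $\zeta$ names no source in $X$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Table Lemma]\label{lem:table}
For every set of at most $2^{s/(32\lambda)}$ matrices, the probability that the
table of $C$ lies in the set is $o(1)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Call $C$ typical if it satisfies the conclusions of the Reconstruction Lemma and
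its table has the property in the Hiding Lemma. By
Lemmas~\ref{lem:hide}--\ref{lem:table}, $C$ is typical with probability $1-o(1)$.
For $t\le s+s/\lambda^{170}$, let $\mathcal G_t$ be the set of typical $C$ whose
function $f$ has a reduced circuit with $t$ gates. Fix one such circuit $D_C$ for
each $C\in\mathcal G_t$.

Suppose first that $t\ge s/2$. Let $C\in\mathcal G_t$, and let $\kappa$ be a code
of $D_C$ with prefix $\Pi$. We show how to recover the pair $(C,\kappa)$ from
$\kappa^*$ and $s+R$ further bits.

For a block $\iota$, let $X_\iota$ be the union of $\Gamma(\rho)$ over its roots
$\rho$. At most $g\sqrt s\le s^{0.6}$ blocks have $|X_\iota|>\sqrt s$. So some
triple $(\iota,e,y)$ with $|X_\iota|\le\sqrt s$ is safe for $\Pi$. With at most
$R$ bits we specify this triple, the set $X_\iota$, and all keys $(\iota,y,i)$. We
can then list the valid inputs with header $(\iota,e,y,j)$ and address $\zeta$,
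for any $j$ and $\zeta$.

If $\zeta$ names no source in $X_\iota$, then block $\iota$ is unchanged by
\eqref{eq:force}. In that case $f$ equals the value of $\rho_j$ on $a_y^\zeta$ at
every listed input. The function determined by $\kappa^*$ differs from $f$ on at
most a fraction $J/s^2<1/2$ of the list, so a majority vote yields this value. The
Reconstruction Lemma now recovers $C$ from $s$ more bits. Then $C$ determines
$D_C$, and $D_C$ and $\kappa^*$ determine $\kappa$.

Each $D_C$ has $2^t$ codes, so $2^t|\mathcal G_t|\le2^{1-J}Z_t\cdot2^{s+R}$. By
\eqref{eq:Z} and \eqref{eq:atom},
\begin{equation}\label{eq:final}
\Pr[C\in\mathcal G_t]\le 2^{\,t-s-J+2R\lambda}\cdot\frac{(n+t+1)!}{s!}.
\end{equation}
The logarithm of the right-hand side is at most $-J+O(s/\lambda^{169})\le-J/2$.

For $t<s/2$ we use $\kappa$ itself in place of $\kappa^*$, and any triple with
$|X_\iota|\le\sqrt s$. This gives \eqref{eq:final} without the term $-J$, and the
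bound is then at most $2^{-s/3}$. Summing over $t$ completes the proof.
\end{proof}

\section{Erasing Wires of an Incompressible Circuit}\label{sec:erase}

We show that almost every string under the reference distribution contains many
long paths that are almost always blocked. We look for them near the end of the
string, because few later gates remain that could read a gate on such a path.

\begin{proof}[Proof of Lemma~\ref{lem:erase}]
Let $q=\lambda^8$, $W=q^4$, and $L=s/W^4$. Note that $L/W=\lambda J$. Divide the
last $LW$ positions, the \emph{tail}, into $L$ \emph{windows} of length $W$. The
range of every position in the tail has size between $s/3$ and $3s$.

Draw a string from the reference distribution and condition on the tokens before
the tail. We may assume that they begin some code with $t$ gates. They then
contain at least $t-LW$ NANDs and so fix the prefix $\Pi$. Call a leaf $\ell$
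\emph{deep} in a window if the following hold.
\begin{itemize}
\item The window ends with a complete postfix expression, and $\ell$ is a push at
depth $q$ in the tree of that expression.
\item The sibling of $\ell$ is not a push.
\item Consider the $q$ subtrees that hang off the path from $\ell$ to the root.
Those that consist of one push of a gate of $\Pi$, or of the NAND of two such
pushes, are probes. The test they define is sparse.
\end{itemize}

\begin{claim}\label{cl:window}
Each window has a deep leaf with probability at least $1/(5W)$.
\end{claim}

\begin{proof}
Read the window from right to left, and continue with fresh tokens, distributed
like its first one, if it runs out. This generates a Galton--Watson tree in which
each vertex has two children or none, with equal probability. Each of the $2^q$
sequences of left and right turns leads to a leaf with probability $2^{-q-1}$.
Given that it does, the shapes of the $q$ side subtrees are independent trees of
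the same kind. We show that this leaf is deep with conditional probability
$1/2-o(1)$.

The sibling is not a push with probability $1/2$. One tree has more than $x$
vertices with probability $O(x^{-1/2})$. So the whole tree fits in the window,
except with probability $O(q\sqrt{q/W})=o(1)$.

Now fix an input in $\Bit^n$. At least half of the gates of $\Pi$ take a common
value on it. Given all shapes, the pushes are independent, and each names one of
those gates with probability at least $1/(6\lambda^3)$. If the common value is 0,
a single such push is a probe of value 0. If it is 1, the NAND of two such pushes
is a probe of value 0. The two shapes have probabilities $1/2$ and $1/8$. So the
input lies in the test with probability at most
\[
\bigl(1-1/(288\lambda^6)\bigr)^q\le e^{-\lambda^2/288}=o(s^{-8}).
\]
By Markov's inequality the test is sparse with probability $1-o(1)$.

The expected number of deep leaves is therefore $1/4-o(1)$. Their number is never
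more than $W$, and the claim follows.
\end{proof}

The windows are independent. So at least $L/(10W)$ of them have a deep leaf,
except with probability $e^{-L/(40W)}$. The expected number of pushes in the tail
that name one of the last $LW$ gates is at most $3(LW)^2/s=3L/W^2$. Their number
is at most $L/(20W)$, except with probability $2^{-L/(20W)}$. Hence the codes for
which one of these two bounds fails have total probability at most $2^{-J}$, and
there are at most $2^{-J}Z_t$ of them. For these we put $\kappa^*=\kappa$.

Every other code has at least $L/(20W)\ge J$ windows that contain a deep leaf and
none of whose gates is ever pushed. Choose one deep leaf in each of $J$ such
windows, and obtain $\kappa^*$ by replacing those pushes with blanks. A reference
string agrees with $\kappa^*$ outside the blanks with probability at least
$(s/3)^J/Z_t$. For fixed positions of the blanks these events are disjoint. So the
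number of such strings $\kappa^*$ is at most
\[
\binom{2t+1}{J}\Bigl(\frac3s\Bigr)^{J}Z_t\le
\Bigl(\frac{42\lambda^{161}}{s}\Bigr)^{J}Z_t\le2^{-J}Z_t .
\]

For (i), fill each blank with a push of the constant 1. Take an input outside the
$J$ tests of the chosen leaves. Each of the $J$ paths then has a side input of
value 0 that depends only on $\Pi$, and the gate it feeds has value 1 whatever the
blank contains. The gates on the path have fan-out one. By induction along the
code, no gate changes its value except those on a path below the blocked gate. In
particular, the output does not change.

For (ii), read $\kappa^*$ from left to right and identify each gate with a gate of
$D$. A gate with no blank input is identified by its pair of inputs. If one input
is a blank, the other is a gate of fan-out one in $D$. This identifies the gate,
and with it the blank.
\end{proof}

\section{Hiding the Address from the Prefix}\label{sec:hide}

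If a triple is not safe, the prefix holds enough information to describe one of
its branches briefly. If no triple is safe, such branches form a cover, and nearly
the whole table has a brief description.

\begin{proof}[Proof of Lemma~\ref{lem:hide}]
Fix $\Pi$, a sparse test $U$, a header, and an address $\zeta$. Among the inputs
with this header, $U$ has density at most $s^{-8}\cdot2^{4\lambda}=s^{-4}$. Call a
tuple $\omega=(\omega_1,\dots,\omega_r)$ \emph{exposed} if the input given by
\eqref{eq:valid} lies in $U$ for more than a fraction $s^{-2}$ of the choices of
$A=(A_1,\dots,A_r)$. Choose greedily, in lexicographic order, a maximal set
$\Omega$ of exposed tuples any two of which differ in \emph{every} component.

Suppose $\Omega$ is not empty. Under the map
$\omega\mapsto(\zeta+A_b\omega_b)_{b\in[r]}$ with random $A$, two distinct members
of $\Omega$ collide with probability exactly $2^{-rz}$. By the Leftover Hash Lemma
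\cite{ILL}, for a uniform $\omega\in\Omega$, the pair consisting of $A$ and the
image of $\omega$ is within distance $\frac12\sqrt{2^{rz}/|\Omega|}$ of uniform.
The set $U$ shows that this distance is at least $s^{-2}-s^{-4}\ge s^{-2}/2$.
Hence $|\Omega|\le2^{rz}s^4$.

By maximality, every exposed tuple shares a component with a member of $\Omega$.
Thus, if $(\iota,e,y)$ is not safe, the keys of some branch of $e$ in block
$\iota$ and row $y$ are determined by $\Pi$ and the following data: the header,
the test, the address, an index into $\Omega$, and the number of the branch. The
data take $rz+z+O(\lambda^9)\le3rz=w/B$ bits.

Now let $T$ be a matrix for which the property fails, for a prefix $\Pi$ and a set
of excluded blocks. We describe $T$. First write $\Pi$, using $2s/\lambda^2$ bits.
Next list the excluded blocks, and write out all entries of $T$ in those blocks
and in the leftover roots. This takes $s^{0.6+o(1)}$ bits.

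For each remaining block $\iota$ and each row $y$, start with $S=\emptyset$. While
some constraint $e$ has no branch inside $S$, use the unsafe triple $(\iota,e,y)$
to describe the keys of a branch of $e$, and add that branch to $S$. Each round
enlarges $S$, so there are at most $m$ rounds. At the end $S$ is a cover. By
Lemma~\ref{lem:cover} fewer than $m/B$ keys remain, and we write them out. The
cost is at most $2mw/B$ bits for each of at most $BR/(mw)$ pairs $(\iota,y)$, or
$2R$ bits in all.

The whole description has at most $3s/\lambda^2<s/(32\lambda)$ bits.
\end{proof}

\section{Properties of the Random Circuit}\label{sec:random}

It remains to prove Lemmas~\ref{lem:rec} and~\ref{lem:table}. Both proofs expose
the pieces in order and use the estimate
\begin{equation}\label{eq:sum}
\sum_{i=1}^R k/N_i\le2\ln k .
\end{equation}

\subsection{Balance}

Let $\varepsilon=s^{-1/6}$. Call step $i\le R+1$ \emph{balanced} if, for all
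$y\ne y'$ and for $v$ uniform among the first $N_i$ nodes, the pair
$(\sigma_y(v),\sigma_{y'}(v))$ is within distance $\varepsilon$ of $\mu$. This
depends only on the pieces before piece $i$.

\begin{lemma}\label{lem:balance}
For every choice of the shapes, all steps are balanced with probability at least
$1-2^{-\sqrt s}$.
\end{lemma}

\begin{proof}
Fix $y\ne y'$. Let $E_i\in\mathbb R^4$ be the vector that counts the four pairs
among the first $N_i$ nodes, minus $N_i\mu$. Let $\|\cdot\|$ be half the
$\ell_1$-norm, and suppose that $\delta_i=\|E_i\|/N_i\le\varepsilon$. Given the
past, the pairs at the leaves of piece $i$ are independent, and each is at
distance $\delta_i$ from $\mu$. If they all had distribution $\mu$, so would every
gate of the piece.

Replace the distributions of the leaves by $\mu$ one at a time, using a coupling
that changes the leaf with probability $\delta_i$. A change reaches an ancestor at
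distance $d$ only if none of the $d$ side inputs carries the pair $(0,0)$. The
side inputs are independent, and each carries that pair with probability at least
$(1-p)^2-k\varepsilon>0.1$. Summing over leaves and ancestors, the conditional
expectation of $E_{i+1}-E_i$ has norm at most
$k\delta_i\sum_{d\ge1}0.9^d=9k\|E_i\|/N_i$.

The deviations of the increments from their conditional expectations are at most
$k$ in each coordinate. By Azuma's inequality, all their partial sums are at most
$s^{0.8}$ in each coordinate, except with probability $\exp(-s^{0.6-o(1)})$. Also
$\|E_1\|\le s^{0.8}$. So, as long as $\delta_j\le\varepsilon$ for all $j<i$,
\[
\|E_i\|\le3s^{0.8}+\sum_{j<i}\frac{9k}{N_j}\|E_j\|.
\]
By induction and \eqref{eq:sum},
$\|E_i\|\le3s^{0.8}\prod_{j<i}(1+9k/N_j)\le3s^{0.8}k^{18}<\varepsilon R$. Hence
$\delta_i\le\varepsilon$ for all $i$. A union bound over $y,y'$ finishes the proof.
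\end{proof}

For $\eta,\eta'\in\Bit^B$, put
$\langle\eta,\eta'\rangle=\frac1B\sum_y(\eta_y-p)(\eta'_y-p)$. Suppose step $i$ is
balanced and $v$ is uniform among the first $N_i$ nodes. Expanding the square
gives, for every fixed $\eta$,
\begin{equation}\label{eq:bessel}
\E_v\bigl[\langle\eta,\sigma(v)\rangle^2\bigr]\le1/B+\varepsilon\le2/B .
\end{equation}

\subsection{Reconstructing the Circuit}

The sets $\Gamma(v)$ are small and rarely overlap. Using \eqref{eq:force}, we can
therefore set the leaves of a typical piece independently of one another and read
off its formula.

\begin{proof}[Proof of Lemma~\ref{lem:rec}]
We begin with the sizes and overlaps.

\begin{claim}\label{cl:load}
There is an integer $g_0=\poly(\lambda)$ such that the following hold with
probability $1-o(1)$: $\sum_v|\Gamma(v)|\le g_0s$, every source lies in at most
$s^{0.1}$ sets $\Gamma(v)$, and every node is the target of at most $\lambda$
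leaves.
\end{claim}

\begin{proof}
Fix a source $\xi$ and a row $y$. Let $M_i$ count the nodes $v$ among the first
$N_i$ with $\xi\in\Gamma_y(v)$, and freeze the count at the first unbalanced step.
A gate of piece $i$ is counted only if an alternating path leads to it from a leaf
whose target is counted. Condition on a balanced past and on the target of one
leaf. An alternating path from that leaf continues past a value 1 only if the next
side input is 1, which has probability at most $p+k\varepsilon<2/3$. So the
expected number of gates on the path is at most
$\sum_{d\ge1}(2/3)^{\lfloor d/2\rfloor}=5$.

Thus $M_{i+1}-M_i$ lies in $[0,k]$ and has conditional expectation at most
$5kM_i/N_i$. It follows that the expectation of $(M_i+k)^{20}$ grows by a factor
$1+O(k/N_i)$ in step $i$. By \eqref{eq:sum},
$\E[(M_{R+1}+k)^{20}]\le\poly(\lambda)$. Summing $\E[M_{R+1}]$ over $\xi$ and $y$
gives the first statement, by Markov's inequality and Lemma~\ref{lem:balance}.
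Moreover $\Pr[M_{R+1}>s^{0.1}/B]\le\poly(\lambda)/s^2$, and a union bound gives
the second.

The number of leaves with a given target is a sum of independent indicators with
mean at most $2\ln k$. It exceeds $\lambda$ with probability at most
$(2e\ln k/\lambda)^\lambda=o(1/s)$.
\end{proof}

Set $g=g_0k^{10}$, so that (i) holds. We use the following terms.
\begin{itemize}
\item A node $v$ is \emph{usable} if $|\Gamma(v)|\le g$ and $\sigma(v)$ is not
constant.
\item Nodes $u$ and $v$ \emph{meet} if $\Gamma(u)\cap\Gamma(v)\neq\emptyset$.
Every node meets itself.
\item A piece is \emph{spread} if its targets are usable and no usable node before
the piece meets the targets of two different leaves. In particular, its targets
have disjoint sets $\Gamma$.
\item A node is \emph{sharp} if it is a usable source, or a gate of a spread piece
all of whose gates are usable.
\item A piece is \emph{clean} if it is spread and each of its targets $u$ is sharp
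and has $\Gamma(u)\cap X=\emptyset$.
\end{itemize}
Given $X$ and the earlier pieces, one can tell which candidates for the next piece
are clean. By \eqref{eq:force}, a usable node $v$ can be forced to either value by
an assignment to $\Gamma(v)$.

\begin{claim}\label{cl:sharp}
Let $u\ne u'$ be sharp. Some assignment to $\Gamma(u)\cup\Gamma(u')$ forces them
to be equal, and another forces them to differ.
\end{claim}

\begin{proof}
Let $u$ precede $u'$. If $u'$ is a source, so is $u$, and the claim is clear.
Otherwise let $v_0,v_1$ be the inputs of $u'$. The set $\Gamma$ of a gate lies in
the union of the sets $\Gamma$ of the targets below it in its piece. Since the
piece of $u'$ is spread, a usable node before it cannot meet both $v_0$ and $v_1$.
A gate in the piece can do so only if it has leaves in both subtrees of $u'$, and
then it does not precede $u'$. So we may assume that $u$ does not meet $v_0$.

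Choose $y$ with $\sigma_y(v_0)=0$. Then $\Gamma_y(v_0)\subseteq\Gamma(u')$, and
copying $a_y$ on $\Gamma_y(v_0)$ forces $u'$ to 1. We remain free to force $u$ to
either value.
\end{proof}

\begin{claim}\label{cl:clean}
Let $F$ and $F'$ be clean candidates for piece $i$. If their roots agree on all
$a_y^\zeta$ such that $\zeta$ names no source in $X$, then $F'$ arises from $F$ by
swapping the two inputs of some gates.
\end{claim}

\begin{proof}
The sets $\Gamma$ of the targets of $F$ and $F'$ contain at most $2kg$ sources,
none in $X$. So we may assign those sources arbitrarily. A target of $F$ meets at
most one target of $F'$, and conversely. Hence the targets fall into groups, each
with at most one target of $F$ and at most one of $F'$, such that nodes in
different groups do not meet.

Suppose a target $u$ of $F$ is not a target of $F'$. On the sources of each other
group, copy some row. This forces all members of that group, and we can choose the
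rows so that $F$ computes $u$ or its negation. As $u$ can still take both values,
$F'$ is not constant. So the group of $u$ contains a target $u'$ of $F'$, and $F'$
computes $u'$ or its negation. This contradicts Claim~\ref{cl:sharp}.

Thus $F$ and $F'$ have the same $k$ targets, and these can be given all $2^k$
combinations of values. So $F$ and $F'$ are equivalent as read-once formulas.
Pushing negations to the leaves turns each into a binary tree of strictly
alternating ORs and ANDs. Such a read-once tree is determined by its function up
to the order of children \cite{KLNSW}.
\end{proof}

We now count the pieces that are not clean. Assume balance and the bounds of
Claim~\ref{cl:load}. By \eqref{eq:bessel} with $\eta=(1,\dots,1)$, the vector
$\sigma(v)$ is constant for only $O(s/B)$ nodes. So for $B\ge k^{11}$, at most
$2s/k^{10}$ nodes are not usable. If this bound and the bound on overlaps hold for
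the nodes before piece $i$, then piece $i$ fails to be spread with conditional
probability at most
\[
k\cdot\frac{2s/k^{10}}{R}+k^2\cdot\frac{(gs^{0.1})^2}{R}\le\frac3{k^8}.
\]
By Markov's inequality, with probability $1-o(1)$ at most $R/k^7$ pieces are not
spread, and then at most $2s/k^7$ nodes are not sharp. If the latter bound holds
for the nodes before a piece, the piece has a target that is not sharp with
conditional probability at most $2/k^5$. So with probability $1-o(1)$ at most
$R/k^4$ pieces have such a target. Finally, for \emph{every} $X$ of size at most
$\sqrt s$, Claim~\ref{cl:load} shows that at most $\lambda s^{0.6}$ pieces have a
target whose set $\Gamma$ intersects $X$. In all, at most $2R/k^4$ pieces are not
clean.

The advice lists these pieces in full. This takes $O(k\lambda)$ bits each, and at
most $R$ bits together. The procedure recovers the other pieces in order, using
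Claim~\ref{cl:clean} and $k-1$ bits per piece for the order of the inputs of its
gates. The advice has at most $R+R(k-1)=s$ bits.
\end{proof}

\subsection{The Entropy of the Table}

There are only $s/\lambda^{200}$ roots, so each has to reveal something about many
wires. We show that $\Omega(s/\lambda)$ leaves lie within distance $O(\log\lambda)$
of a root, and that most of their targets are noticeably correlated with that
root.

\begin{proof}[Proof of Lemma~\ref{lem:table}]
Fix the shapes. Let $h=\log\lambda$ and $d_0=2^{206}$. For $0\le j\le h$, let
\emph{zone} $j$ consist of the pieces $i$ with $R/2^{j+1}<i\le R/2^j$. It has
$s/2^{j+1}$ leaves, and its pieces have $N_i\le s/2^{j-1}$.

Let $\Lambda_0$ contain one leaf of depth at most $\log k$ from each piece in zone
0. Let $\Lambda_{j+1}$ consist of the leaves in zone $j+1$ that lie at most $d_0$
levels below the target of a leaf in $\Lambda_j$, within the piece of that target.
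Thus $\Lambda_j$ depends only on the targets in zones $0,\dots,j-1$.

\medskip\noindent\emph{Step 1: $\Lambda_h$ is large.}
At least half of the leaves of any piece have depth at least $d_0$. Given
$\Lambda_j$, such a leaf in zone $j+1$ joins $\Lambda_{j+1}$ with probability at
least $\frac12\min(1,\,d_02^{j-1}|\Lambda_j|/s)$. So the conditional expectation of
$|\Lambda_{j+1}|$ is at least $\min(s/2^{j+4},\,d_0|\Lambda_j|/32)$. Changing one
target changes $|\Lambda_{j+1}|$ by at most $k$. By McDiarmid's inequality and
induction from $|\Lambda_0|=R/2$, with probability $1-o(1)$ we have
\[
|\Lambda_{j+1}|\ge\min\bigl(s/2^{j+5},\;2^{200}|\Lambda_j|\bigr)
\qquad\text{for all } j<h .
\]
Since $2^{200h}=k$, this gives $|\Lambda_h|\ge s/(16\lambda)$.

\medskip\noindent\emph{Step 2: most leaves of $\Lambda_h$ are correlated with a
root.}
A \emph{route} is a sequence $(\ell_0,v_1,\ell_1,\dots,v_h,\ell_h)$ in which
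$\ell_0\in\Lambda_0$, each $v_j$ is a gate in zone $j$, and $\ell_j$ is a leaf at
most $d_0$ levels below $v_j$. The route is \emph{present} if $v_j$ is the target
of $\ell_{j-1}$ for all $j\ge1$. At most $R\,2^{d_0h}=R\lambda^{d_0}$ routes are
present, and their last leaves form $\Lambda_h$. Put
\[
\tau=\tfrac12(1-p)\,p^{\,1+\log k+d_0h}=1/\poly(\lambda).
\]
We require $B\ge32\lambda^{d_0}/\tau^2$.

Condition on a given route being present. Let $\rho$ be the root above $\ell_0$,
and let $u$ be the target of $\ell_h$. Grafting the subtree of $v_j$ onto
$\ell_{j-1}$ for each $j$ expresses $\rho$ as a read-once formula in leaves of the
$h+1$ pieces. In this formula $\ell_h$ has some depth $d\le\log k+d_0h$. The
targets of these leaves are not affected by the conditioning. The condition has
probability at least $s^{-h}$, so by Lemma~\ref{lem:balance} all steps are still
balanced except with probability $\varepsilon$. Expose the pieces in order. For
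$y\ne y'$, the pairs of values at the leaves of the formula are then jointly
within distance $(h+1)k\varepsilon+\varepsilon\le1/B$ of independent samples from
$\mu$.

Let $Y_y=(\sigma_y(\rho)-p)(\sigma_y(u)-p)$. If $\beta$ is 1 with probability $p$,
then $\E[\NAND(\alpha,\beta)-p]=-p(\alpha-p)$ for each fixed bit $\alpha$. So for
exact samples from $\mu$, the variables $Y_y$ and $Y_{y'}$ would be independent
with mean $\theta=(-p)^dp(1-p)$, where $|\theta|\ge2\tau$. It follows that
\[
\E\bigl[(\langle\sigma(\rho),\sigma(u)\rangle-\theta)^2\bigr]\le3/B .
\]
Say that the route fails if $|\langle\sigma(\rho),\sigma(u)\rangle|<\tau$. This has
conditional probability at most $3/(B\tau^2)$. So the expected number of present
routes that fail is at most $R$, and with probability $1-o(1)$ their number is
below $s/(32\lambda)$.

For $\ell\in\Lambda_h$, let $\rho(\ell)$ be the root of the first present route
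that ends in $\ell$. Say that $\ell$ \emph{matches} a matrix $T_0$ if
$|\langle\eta,\sigma(u)\rangle|\ge\tau$, where $u$ is the target of $\ell$ and
$\eta$ is the column of $T_0$ for $\rho(\ell)$. We have shown that with
probability $1-o(1)$ all steps are balanced, $|\Lambda_h|\ge s/(16\lambda)$, and at
least half of $\Lambda_h$ matches the table of $C$.

\medskip\noindent\emph{Step 3: a fixed matrix is rarely matched.}
Fix $T_0$ and the targets in zones $0,\dots,h-1$. This fixes $\Lambda_h$ and all
$\rho(\ell)$. Expose the remaining pieces in order. Given a balanced past, the
leaves of $\Lambda_h$ in a piece match $T_0$ independently. By \eqref{eq:bessel},
each does so with probability at most $2/(B\tau^2)\le1/16$. So the probability that
all steps are balanced and at least half of $\Lambda_h$ matches $T_0$ is at most
\[
2^{|\Lambda_h|}\cdot16^{-|\Lambda_h|/2}=2^{-|\Lambda_h|}.
\]
When $|\Lambda_h|\ge s/(16\lambda)$, a union bound over $2^{s/(32\lambda)}$
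matrices $T_0$ gives probability $o(1)$. Together with Step 2, this proves the
lemma.
\end{proof}

\section{Future Directions}\label{sec:future}

\subsection{Polynomial Time}

The function $f$ has $\polylog(s)$ variables, whereas a polynomial-time reduction
of this kind would need $O(\log s)$. There are two sources of the excess. An
address has to be long enough to expose nearly every gate of $C$. An input also
contains one encryption per branch, and the number of branches has to be large for
the gap in Lemma~\ref{lem:cover} to outweigh the polylogarithmic loss in the
Erasure Lemma. Both would have to be overcome. Randomness is likely to remain
useful, since a deterministic polynomial-time mapping reduction would separate
$\mathsf{EXP}$ from $\mathsf{ZPP}$ \cite{MW}.

\subsection{Other Bases}

We use two special features of NAND. First, swapping the inputs of gates is the
only way to rewrite a read-once NAND formula, which is why \eqref{eq:Z} and
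\eqref{eq:atom} match so closely. Over a basis with associative gates, a gate of
fan-out one can also be regrouped, and the distribution of $C$ would have to take
this into account. Second, the fixed point $p$ keeps the gates of $C$ away from
being constant, which we need in Section~\ref{sec:random}. The design of $f$ and
the Hiding Lemma use neither feature. We expect Theorem~\ref{thm:main} to hold for
the De Morgan basis and the full binary basis too, and leave this open.

\end{document}
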